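\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\KK}{\overline{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\df}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exam}[equation]{Example}

\title{Kernels in Milnor $K$-theory that are not generated by symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

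\begin{document}

\begin{abstract}
We disprove Vishik's conjecture that the kernel of
$K^M_*(F)/2\to K^M_*(F(q))/2$ is generated by symbols for every quadratic
form $q$. It fails in degree $5$ for an $8$-dimensional form over a rational
function field over $\mathbb{C}$, and the Witt kernel of this form is not
generated by Pfister forms. In degree $6$ the kernel need not even be generated
by norms of symbols. For every prime $\ell$, we also give a finite
intersection of principal ideals in mod-$\ell$ Milnor $K$-theory, each
generated by a symbol, which is not generated by symbols.
\end{abstract}

\maketitle

Let $q$ be a quadratic form over a field $F$ of characteristic $0$, and let
$F(q)$ be the function field of the quadric $q=0$. Which elements of
$K^M_*(F)/2$ vanish over $F(q)$? For a Pfister neighbor, Orlov, Vishik and
Voevodsky \cite{OVV} showed that they form the principal ideal generated by the
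associated symbol. Norm varieties have the same property modulo any prime
$\ell$; see \cite{MS2} and \cite{WZ}. For an arbitrary $q$ the kernel need not
be principal, but Vishik conjectured that it is always generated by symbols
(see \cite{V} and \cite[Conjecture 1.2]{Sc}). This is known in degrees $n\le3$
by Arason \cite{Ar}, and in degree $4$ for $\dim q\ge5$ by Kahn, Rost and
Sujatha \cite{KRS}. If $\dim q>2^n$, the kernel is zero in degree $n$ by
\cite[4.2]{OVV}.

There is an older, parallel problem for the \emph{Witt kernel} $W(F(q)/F)$,
the kernel of $W(F)\to W(F(q))$: is it a Pfister ideal in the sense of Elman,
Lam and Wadsworth \cite{ELW}, that is, an ideal generated by Pfister forms?
Positive results are due to Fitzgerald \cite{Fi}.

Our main result settles both problems in the negative. Throughout, $k$ is an
algebraically closed field of characteristic $0$.

\begin{thm}\label{thm:main}
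There is an $8$-dimensional quadratic form $q$ over the rational function field
$F=k(s,t_1,t_2,x_1,x_2,x_3)$ such that:
\begin{itemize}
\item[(a)] the kernel of $K^M_5(F)/2\to K^M_5(F(q))/2$ is not generated by
symbols;
\item[(b)] the ideal $W(F(q)/F)$ is not generated by Pfister forms.
\end{itemize}
\end{thm}

By the results quoted above, $5$ is the least degree in which (a) can happen for
a form of dimension at least $5$. The proof gives such examples in every degree
$n\ge5$ and in every dimension $\ge8$; see Remark~\ref{rem:dims}.

\begin{exam}\label{ex:main}
The form is explicit. Let $\lambda$ be a primitive cube root of unity, and set
\begin{align*}
c_1&=1-\frac{4(t_1^2-t_1)}{\lambda s}, &
c_2&=1-\frac{4(t_2^2-t_2)}{s},\\
c_3&=1-\frac{4(1+s)(t_1^2t_2^2-t_1t_2)}{(\lambda-1)s}, &
c_4&=1-\frac{4(t_1^6-t_1^3)}{\lambda s}.
\end{align*}
We may take
\[
q=\df{1,\ x_1,\ x_2,\ x_3,\ c_1x_1x_2,\ c_2x_1x_3,\ c_3x_2x_3,\ c_4x_1x_2x_3}.
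\]
The class $\{x_1,x_2,x_3\}\cdot\big(\{1+s,t_1\}+\{1+\lambda s,t_2\}\big)$
vanishes over $F(q)$, but it is not a sum of symbols that vanish over $F(q)$.
\end{exam}

The annihilator of a symbol is described in \cite{OVV} and \cite{WZ} by means
of norms. One might therefore hope to save the conjecture by allowing norms of
symbols from finite extensions. This also fails.

\begin{thm}\label{thm:norms}
There is a $16$-dimensional form $q$ over $F=k(s,t_1,t_2,t_3,x_1,\dots,x_4)$
and an element $\alpha$ of $K^M_6(F)/2$ which vanishes over $F(q)$, but which
is not the class of any element of $I^6(F)\cap W(F(q)/F)$.

In particular, $\alpha$ is not a sum of norms $N_{F'/F}(\gamma)$, where $F'/F$
is finite and $\gamma$ is a symbol vanishing over $F'(q)$.
\end{thm}

It follows that Vishik's conjecture is also false over fields having no proper
extensions of odd degree. We will deduce Theorems \ref{thm:main} and
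\ref{thm:norms} from the following result about annihilators.

\begin{thm}\label{thm:ann}
\textup{(a)} For every prime $\ell$ there are four units $c_j$ of
$E=k(s,t_1,t_2)$ and an element $\beta$ of $K^M_2(E)/\ell$ which lies in the
ideal $J=\bigcap_j\ann(\{c_j\})$, but is not a sum of symbols lying in $J$.
If $\ell=2$, then $\beta$ is the class of a form in $I^2(E)$ having every $c_j$
as a similarity factor.

\textup{(b)} For $\ell=2$ there are nine units $c_j$ of $E=k(s,t_1,t_2,t_3)$
and an element $\beta$ of $K^M_2(E)/2$ lying in $\bigcap_j\ann(\{c_j\})$, such
that no form in $I^2(E)$ with class $\beta$ has every $c_j$ as a similarity
factor.
\end{thm}

\begin{cor}\label{cor:ideals}
For every prime $\ell$, the ring $K^M_*(k(s,t_1,t_2,x))/\ell$ has five
principal ideals, each generated by a symbol of length one, whose intersection
is not generated by symbols.
\end{cor}

To prove Theorem \ref{thm:ann}, we specialize $s$ to the uniformizer of an
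$\ell$-adic field. A class in the first step of Kato's filtration then has a
leading term, which is a differential form over the residue field. In case (a),
the leading term of $\beta$ is $\dlog t_1+\bar\lambda\dlog t_2$ with
$\bar\lambda\notin\FF_\ell$. The conditions $\{c_j\}\gamma=0$ force the leading
term of $\gamma$ to approximate a multiple of this form. On the other hand, the
leading term of a symbol is proportional to an exact form, so for a symbol this
multiple is zero.

The valuation has residue characteristic $\ell$, so the method does not apply to
fields of odd characteristic when $\ell=2$.

\begin{question}
Does Vishik's conjecture hold in odd characteristic? Does it hold for forms of
dimension $5$, $6$ and $7$?
\end{question}

We also leave open the question, raised in \cite{WZ}, whether the annihilator of
a single symbol is generated in degree one when $\ell$ is odd.

\begin{rem}
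Dyadic valuations on fields containing $\mathbb{C}$ were used by Chapman and
Tignol \cite{CT} to construct Pfister forms without a common slot. The relation
between Kato's filtration and wild Pfister forms or symbol algebras is studied by
Garibaldi and Petersson in \cite{GP}; Lemma \ref{lem:symbol} is a statement of
that kind. The parity argument for Theorem \ref{thm:ann}(b) was suggested by the
example of Bayer-Fluckiger, Parimala and Qu\'eguiner-Mathieu \cite{BPQ}, in
which an Arason invariant does not descend from the function field of a
Severi--Brauer variety.
\end{rem}

\subsection*{Notation and conventions}
We fix a prime $\ell$ and a primitive $\ell$-th root of unity $\zeta$, and set
$\varpi=(\zeta-1)^\ell$. We abbreviate $K^M_n(F)/\ell$ to $\KK_n(F)$. All our
fields of characteristic $0$ contain $\zeta$ and $\sqrt{-1}$, so $-1$ is an
$\ell$-th power and $\{a,a\}=0$. In the Witt ring we have $2=0$ and
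$\pf{a}=\df{1,a}$. When $\ell=2$ we identify $I^n(F)/I^{n+1}(F)$ with
$\KK_n(F)$, using \cite[4.1]{OVV}. Recall that a Pfister form is hyperbolic if
and only if its symbol is zero.

\section{Kato's filtration}

In this section $L$ is a complete discretely valued field of characteristic $0$,
with valuation $v$, uniformizer $\pi$, and residue field $\kappa$ of
characteristic $\ell$. We set $e=v(\varpi)$, a positive multiple of $\ell$. A
tilde denotes a lift from $\kappa$ to $L$.

For $i\ge1$, let $U^i\subset\KK_n(L)$ be the subgroup generated by the symbols
$\{1+a,u_2,\dots,u_n\}$ with $v(a)\ge i$. Let $H^n_\ell(\kappa)$ be the quotient
of $\Omega^{n-1}_\kappa$ by the exact forms and the forms
$(x^\ell-x)\dlog u_2\wedge\dots\wedge\dlog u_n$. The following result is due to
Kato \cite{Ka} and Bloch--Kato \cite[\S\S2, 4, 5]{BK}.

\begin{thm}\label{thm:kato}
\textup{(i)} The map
$(\gamma',\gamma'')\mapsto\tilde\gamma'+\tilde\gamma''\cdot\{\pi\}$ is an
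isomorphism from $\KK_n(\kappa)\oplus\KK_{n-1}(\kappa)$ to $\KK_n(L)/U^1$.
The maps $\dlog:\KK_n(\kappa)\to\Omega^n_\kappa$ are injective.

\textup{(ii)} Suppose that $0<i<e$, that $\ell\nmid i$ and that $v(\theta)=i$.
There is an isomorphism $\Omega^{n-1}_\kappa\cong U^i/U^{i+1}$ given by
\[
x\dlog u_2\wedge\dots\wedge\dlog u_n\mapsto
\{1+\theta\tilde x,\tilde u_2,\dots,\tilde u_n\}.
\]

\textup{(iii)} We have $U^{e+1}=0$ and
$U^e\cong H^n_\ell(\kappa)\oplus H^{n-1}_\ell(\kappa)$. The symbols
$\{1+\varpi\tilde x,\tilde u_2,\dots,\tilde u_n\}$ and
$\{1+\varpi\tilde x,\tilde u_2,\dots,\tilde u_{n-1},\pi\}$ correspond to the
forms $x\dlog u_2\wedge\cdots$ in the first and second summand, respectively.
\end{thm}

We will use (ii) only for $\theta=\pi$ and for $\theta=\varpi/\pi$.

\begin{defn}
The \emph{leading form} of $\gamma\in U^1\subset\KK_n(L)$ is its image in
$U^1/U^2\cong\Omega^{n-1}_\kappa$, computed with $\theta=\pi$. It may be zero.
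\end{defn}

\begin{lem}\label{lem:products}
Let $c=1+(\varpi/\pi)\tilde y$ with $y\in\kappa^\times$, and let
$\gamma\in\KK_n(L)$.
\begin{itemize}
\item[(a)] If $\gamma\in U^1$ has leading form $\omega$, then
$\{c\}\gamma\in U^e$. Its component in $H^n_\ell(\kappa)$ is $\pm y\omega$.
\item[(b)] If $\gamma$ has class $(\gamma',\gamma'')$ modulo $U^1$ and
$\{c\}\gamma\in U^e$, then
\[
y\dlog\gamma'=\pm\,dy\wedge\dlog\gamma''.
\]
\end{itemize}
The signs depend only on $n$.
\end{lem}

\begin{proof}
Let $a$ and $b$ be nonzero elements of the maximal ideal. The Steinberg relation
for the element $(1+a)/(1-ab)$ expands to
\[
\{1+a,1+b\}=\{1-ab,\ a(1+b)/(1+a)\}.
\]
Hence $U^i\cdot U^j\subset U^{i+j}$. Since $U^{e+1}=0$, it follows that
$\{c\}U^2=0$, and that
$\{1+\pi\tilde x,c\}=\{1-\varpi\tilde x\tilde y,\pi\tilde x\}$ for
$x\in\kappa^\times$. This proves (a).

The Steinberg relation for $c$ gives $\{c,\pi\}=\{c,\tilde y\}$, because
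$\varpi$ is an $\ell$-th power. By (a), it follows that
$\{c\}\gamma\equiv\{c\}\tilde\gamma'\pm\{c,\tilde y\}\tilde\gamma''$ modulo
$U^e$. Now (b) follows from Theorem \ref{thm:kato}(ii) with $\theta=\varpi/\pi$.
\end{proof}

\begin{lem}\label{lem:symbol}
Let $\gamma\in U^1\subset\KK_2(L)$ be a symbol whose leading form $\omega$ is
nonzero. Then $\omega\wedge du=0$ for some $u\in\kappa$ which is not an
$\ell$-th power.
\end{lem}

\begin{proof}
A symbol vanishes over a field exactly when its symbol algebra splits there
\cite[\S15]{Mi}. Thus the algebra $D$ of $\gamma$ is a division algebra of degree
$\ell$. Its ramification index divides $\ell$, and the product of its
ramification index and residue degree is $\ell^2$ \cite[\S13]{Re}. Hence $D$
contains a unit $z$ whose residue $\bar z$ is not in $\kappa$. The field $L(z)$
splits $D$, and both $L(z)/L$ and $\kappa(\bar z)/\kappa$ have degree $\ell$.

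If $\bar z$ were separable over $\kappa$, then $L(z)/L$ would be unramified and
$\Omega^1_\kappa$ would inject into $\Omega^1_{\kappa(\bar z)}$. The leading form
of $\gamma$ over $L(z)$ would then be nonzero, which is absurd. Therefore
$u=\bar z^{\ell}$ lies in $\kappa\setminus\kappa^\ell$, and the norm $N(z)$ is a
lift of $u$. The projection formula gives $\gamma\cdot\{N(z)\}=0$. The leading
form of this product is $\omega\wedge\dlog u$.
\end{proof}

\section{The annihilated classes}\label{sec:classes}

We treat the two parts of Theorem \ref{thm:ann} together. Let $r$ be $2$ or $3$,
and assume that $\ell=2$ if $r=3$. Let $\lambda\in k$ be a primitive
$(\ell^r-1)$-st root of unity. For $1\le i\le r$ set $\lambda_i=\lambda^{i-1}$
and $a_i=1+\lambda_is$. Our field and our class are
\[
E=k(s,t_1,\dots,t_r),\qquad
\beta=\{a_1,t_1\}+\dots+\{a_r,t_r\}\in\KK_2(E).
\]

The units $c_j$ will be indexed by a set $B$ of monomials. It consists of the
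$t^m=\prod t_i^{m_i}$ with $0\ne m\in\{0,1\}^r$, together with
$b'=t_1^{1+\ell}$ and, if $r=3$, also $b''=t_1^5$. Thus $B$ has four elements if
$r=2$ and nine if $r=3$. Write $m(b)\in\{0,1\}^r$ for the exponent vector of $b$
modulo $\ell$.

Fix $b\in B$ and set $m=m(b)$. Let $i_0$ be the first index with $m_{i_0}=1$.
For $i\neq i_0$ set
\[
\chi_i=a_i/a_{i_0}^{m_i}=1+\mu_is+O(s^2),\qquad
\mu_i=\lambda_i-m_i\lambda_{i_0}.
\]
With this notation we have
\begin{equation}\label{eq:beta}
\beta=\{a_{i_0},b\}+\sum\nolimits_{i\ne i_0}\{\chi_i,t_i\}.
\end{equation}

\begin{defn}\label{def:c}
If $r=2$ there is only one $\chi_i$. Call it $\chi$, and set
\[
c_b=\frac{\chi-z^\ell}{\chi-1}=1-\frac{z^\ell-1}{\chi-1},\qquad
z=1+(\zeta-1)b.
\]
If $r=3$, call the two elements $\chi,\chi'$ and their linear coefficients
$\mu,\mu'$. Choose $\rho\in k$, depending only on $m$, with $\rho^2=\mu/\mu'$.
Set
\[
\nu=\frac{\chi-1}{\chi'-1},\qquad u=\rho+\frac1b,\qquad
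w'=\frac{u-\nu}{u^2-\nu},\qquad w=uw'.
\]
Then $w^2-w=\nu(w'^2-w')$, so we may define
\[
c_b=1-\frac{4(w^2-w)}{\chi-1}=1-\frac{4(w'^2-w')}{\chi'-1}.
\]
In both cases $c_b$ is a unit of the field $k(s,b)$.
\end{defn}

For $r=\ell=2$ these are the four functions of Example \ref{ex:main}.

\begin{lem}\label{lem:killed}
We have $\{\chi_i,c_b\}=0$ for $i\ne i_0$, and $\{a_{i_0},b,c_b\}=0$.
Consequently $\{c_b\}\beta=0$.
\end{lem}

\begin{proof}
For each $i$ we have $c_b=(\chi_i-z^\ell)/(\chi_i-1)$ for some $z$; when $r=3$,
take $z=1-2w$ or $z=1-2w'$. The first assertion is therefore a consequence of the
Steinberg relation. The field $k(s,b)$ is $C_2$, so $c_b$ is a reduced norm from
the symbol algebra $(a_{i_0},b)$. Thus $c_b$ is a norm from a splitting field of
this algebra, and the second assertion follows from the projection formula. Now
apply \eqref{eq:beta}.
\end{proof}

When $\ell=2$, we lift $\beta$ to the form $\varphi=\sum_i\pf{a_i,t_i}$ in
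$I^2(E)$.

\begin{lem}\label{lem:witt}
If $\ell=2$, then $\pf{c_b}\varphi$ lies in $I^4(E)$. Its class in $\KK_4(E)$ is
$\{c_b\}\xi_m$, where $m=m(b)$ and
\[
\xi_m=\sum\nolimits_{i<j}m_im_j\{a_{i_0},t_i,t_j\}.
\]
If $r=2$, then $\pf{c_b}\varphi=0$.
\end{lem}

\begin{proof}
Since $\pf{c_b,\chi_i}=0$, we have $\pf{c_b,a_i}=m_i\pf{c_b,a_{i_0}}$ for all
$i$. Hence $\pf{c_b}\varphi=\pf{c_b,a_{i_0}}\sum_im_i\pf{t_i}$. We also have
$\pf{c_b,a_{i_0}}\pf{t^m}=0$ by Lemma \ref{lem:killed}, and
\[
\pf{t^m}=\prod\nolimits_i\big(1+m_i\pf{t_i}\big)-1\equiv
\sum\nolimits_im_i\pf{t_i}+\sum\nolimits_{i<j}m_im_j\pf{t_i,t_j}\pmod{I^3}.
\]
This proves the first two assertions. If $r=2$, then $E$ is $C_3$ and
$I^4(E)=0$.
\end{proof}

We now explain how to specialize. Any finite list of relations in $\KK_*(E)$
already holds over $k_0(s,t_1,\dots,t_r)$ for some finitely generated subfield
$k_0$ of $k$. We may assume that $k_0$ contains $\zeta$, $\sqrt{-1}$, $\lambda$
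and the $\rho$'s. Since $\Q_\ell$ has infinite transcendence degree, $k_0$ embeds
in a finite extension $F_0$ of $\Q_\ell$. Let $\pi$ be a uniformizer of $F_0$,
and let $\FF$ be its finite residue field. Let $L$ be the completion of
$F_0(t_1,\dots,t_r)$ for the Gauss valuation. It has uniformizer $\pi$ and
residue field
\[
\kappa=\FF(t_1,\dots,t_r).
\]
Specialization at the place $s=\pi$ (see \cite[III.7.3]{WK}) gives a ring
homomorphism
\begin{equation}\label{eq:spec}
\KK_*(k_0(s,t_1,\dots,t_r))\to\KK_*(L).
\end{equation}
It sends symbols to symbols, and it sends $\{f\}$ to $\{f(\pi)\}$ if $f$ is a
unit at $s=\pi$. We keep the same names for the images of $a_i$, $c_b$, $\beta$
and $\xi_m$.

The residues $\bar\lambda_1,\dots,\bar\lambda_r$ are linearly independent over
$\FF_\ell$. Hence the $\bar\mu_i$ belonging to $m$ span an $\FF_\ell$-subspace
$V_m$ of $\FF$ of dimension $r-1$. We write $\wp(f)=f^\ell-f$.

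\begin{lem}\label{lem:P}
In $L$ we have $c_b=1+(\varpi/\pi)\tilde y$ with $y=P_m(b)$, where $m=m(b)$.
Here $P_m\in\FF[X]$ is an additive polynomial of degree $\ell^{r-1}$ with nonzero
linear coefficient, and $V_m\cdot P_m\subset\wp(\FF[X])$.
\end{lem}

\begin{proof}
Suppose that $r=2$. Since $\ell/(\zeta-1)^{\ell-1}$ has residue $-1$, the element
$(z^\ell-1)/\varpi$ is integral with residue $\wp(b)$. Thus
$P_m=-\wp(X)/\bar\mu$, where $\mu$ is the linear coefficient of $\chi$.

Suppose that $r=3$, so that $\varpi=4$. The residue of $\nu$ is $\bar\rho^2$,
which is neither $0$ nor $1$. Therefore $u^2-\nu$ has residue $b^{-2}$. It
follows that $w'$ has residue $W'(b)$, where
$W'=(\bar\rho^2+\bar\rho)X^2+X$. Similarly $w$ has residue $W(b)$, where $W$ is
the polynomial $(\bar\rho+X^{-1})W'$. Thus
$P_m=\wp(W')/\bar\mu'=\wp(W)/\bar\mu$. This has the stated properties.
\end{proof}

\section{Reducing to Theorem \ref{thm:ann}}

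In this section we deduce Theorems \ref{thm:main} and \ref{thm:norms} and
Corollary \ref{cor:ideals} from Theorem \ref{thm:ann}. Until the proof of the
corollary we take $\ell=2$.

Let $R(F)$ denote either $\KK_*(F)$ or $W(F)$, and let $[a]$ denote $\{a\}$ or
$\pf a$ accordingly. For $\sigma\in R(F)$, set
$G(\sigma)=\{a\in F^\times:[a]\sigma=0\}$. This is a group containing the
squares; in the Witt ring it is the group of similarity factors. If
$y\in G(\sigma)$, then $[ay]\sigma=[a]\sigma$ for all $a$.

Given units $x_1,\dots,x_N$ and a subset $S$ of $\{1,\dots,N\}$, we write
$x_S=\prod_{i\in S}x_i$. The next lemma adapts the usual proof that Pfister forms
are round.

\begin{lem}\label{lem:round}
Let $q$ be the diagonal form with the $2^N$ entries $y_Sx_S$, where every $y_S$
lies in $G(\sigma)$. Set $\tau=[x_1]\cdots[x_N]\sigma$. Then every nonzero value
of $q$ lies in $G(\tau)$. If $q$ is isotropic, then $\tau=0$.
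\end{lem}

\begin{proof}
The case $N=0$ is clear. For $N>0$, write $q=q_0\perp x_Nq_1$ and
$\tau=[x_N]\tau'$. By induction, the lemma holds for $q_0$ and $q_1$ with $\tau'$
in place of $\tau$. Let $f=f_0+x_Nf_1$ be the value of $q$ at a nonzero vector,
where $f_i$ is a value of $q_i$.

If $f_0=f_1=0$, then $q_0$ or $q_1$ is isotropic, and $\tau'=0$. If exactly one
$f_i$ is zero, then $f$ lies in $G(\tau')$ or in $x_NG(\tau')$, hence in
$G(\tau)$. Otherwise set $w=-x_Nf_1/f_0$. Then $\tau=[w]\tau'$ and $f=f_0(1-w)$.
If $f=0$, then $w=1$ and $\tau=0$. If $f\ne0$, then $f\in G(\tau)$ because
$[w][1-w]=0$.
\end{proof}

Now let $c_1,\dots,c_d$ be units of a field $E$, and choose $N\ge2$ with
$2^N-N-1\ge d$. Let $F=E(x_1,\dots,x_N)$ be the rational function field. Choose
distinct subsets $S_1,\dots,S_d$, each with at least two elements. Set
$y_{S_j}=c_j$, set $y_S=1$ for all other $S$, and let
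\begin{equation}\label{eq:q}
q=\perp_S\df{y_Sx_S}.
\end{equation}

\begin{lem}\label{lem:necessary}
If $\gamma\in R(F)$ vanishes over $F(q)$, then every $c_j$ lies in $G(\gamma)$.
\end{lem}

\begin{proof}
Let $a$ be one of the entries $x_i$ or $c_jx_{S_j}$. Then $q$ is isotropic over
$F(\sqrt a)$, so $F(\sqrt a)(q)$ is purely transcendental over $F(\sqrt a)$.
Hence $\gamma$ vanishes over $F(\sqrt a)$. In $\KK_*$ this implies
$\{a\}\gamma=0$ by the projection formula, since $N(\sqrt a)=-a$. In the Witt
ring it implies that $\gamma$ is a multiple of $\pf a$, and $\pf{a,a}=0$. Thus
the group $G(\gamma)$ contains all the $x_i$ and all the $c_jx_{S_j}$.
\end{proof}

Let $\partial:R(F)\to R(E)$ be the composite of the tame symbols, or of the
second residue maps, at $x_N,\dots,x_1$. It is $R(E)$-linear, and
$\partial([x_1]\cdots[x_N]\sigma)=\sigma$ for $\sigma\in R(E)$. At each step, a
symbol or a Pfister form can be rewritten so that at most one slot is not a unit.
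Therefore $\partial$ sends symbols to symbols, and scalar multiples of Pfister
forms to scalar multiples of Pfister forms (or to zero). It maps $I^n(F)$ to
$I^{n-N}(E)$, compatibly with the map on $\KK_*$.

\begin{prop}\label{prop:reduction}
Let $J=\bigcap_j\ann(\{c_j\})\subset\KK_*(E)$, and let $\beta\in J$ have degree
$2$. Then $\alpha=\{x_1,\dots,x_N\}\beta$ vanishes over $F(q)$.
\begin{itemize}
\item[(a)] If $\beta$ is not a sum of symbols in $J$, then $\alpha$ is not a sum
of symbols vanishing over $F(q)$.
\item[(b)] Suppose in addition that $\beta$ is the class of $\varphi\in I^2(E)$,
with every $c_j$ in $G(\varphi)$. Then $W(F(q)/F)$ is not generated by Pfister
forms.
\item[(c)] If $\beta$ is not the class of any $\psi\in I^2(E)$ with every $c_j$
in $G(\psi)$, then $\alpha$ is not the class of an element of
$I^{N+2}(F)\cap W(F(q)/F)$.
\end{itemize}
\end{prop}

\begin{proof}
Lemma \ref{lem:round}, applied over $F(q)$, shows that $\alpha$ vanishes there.
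By Lemma \ref{lem:necessary} and linearity, if $\gamma\in R(F)$ vanishes over
$F(q)$ then every $c_j$ lies in $G(\partial\gamma)$. Since $\partial\alpha=\beta$,
parts (a) and (c) follow by applying $\partial$.

In (b), the form $\pf{x_1,\dots,x_N}\varphi$ lies in $W(F(q)/F)$ by Lemma
\ref{lem:round}. Suppose that it is a sum of scalar multiples of Pfister forms in
this kernel. Applying $\partial$, we get $\varphi=\sum\df{u_i}\pi_i$, where the
$\pi_i$ are Pfister forms over $E$ and every $c_j$ lies in every $G(\pi_i)$. No
$\pi_i$ is $\df1$: otherwise the $c_j$ would be squares, and $J$ would contain all
symbols. Let $\pf{g_1},\dots,\pf{g_p}$ be the one-fold forms among the $\pi_i$,
with coefficients $u_1,\dots,u_p$. Since $\varphi\in I^2$, the product of the
$g_i$ is a square. From the identities $\df u\pf g=\pf g+\pf{u,g}$ and
$\pf{gg'}=\pf g+\pf{g'}+\pf{g,g'}$ we obtain
\[
\beta=\sum\nolimits_i\{u_i,g_i\}+\sum\nolimits_{i<j}\{g_i,g_j\}
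+(\text{the symbols of the two-fold }\pi_i).
\]
All of these symbols lie in $J$, contrary to the hypothesis on $\beta$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:norms}]
For Theorem \ref{thm:main}, combine Theorem \ref{thm:ann}(a) with Proposition
\ref{prop:reduction}(a,b), taking $d=4$ and $N=3$. For the first assertion of
Theorem \ref{thm:norms}, combine Theorem \ref{thm:ann}(b) with Proposition
\ref{prop:reduction}(c), taking $d=9$ and $N=4$.

Finally, let $F'/F$ be finite and let $\gamma\in\KK_6(F')$ be a symbol vanishing
over $F'(q)$. Its Pfister form is hyperbolic over $F'(q)=F'\otimes_FF(q)$, so a
Scharlau transfer of this form lies in $W(F(q)/F)$. By \cite{Ar}, the transfer
lies in $I^6(F)$ and has class $N_{F'/F}(\gamma)$. Hence $\alpha$ is not a sum of
such norms.
\end{proof}

\begin{rem}\label{rem:dims}
The proof of Proposition \ref{prop:reduction} applies equally to any diagonal
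subform of \eqref{eq:q} that retains the entries $1$, $x_i$ and $c_jx_{S_j}$.
Taking $d=4$ and $N=n-2$, we see that both parts of Theorem \ref{thm:main} hold,
with $5$ replaced by any degree $n\ge5$, for forms of every dimension from $n+3$
to $2^{n-2}$ over $k(s,t_1,t_2,x_1,\dots,x_{n-2})$.
\end{rem}

\begin{proof}[Proof of Corollary \ref{cor:ideals}]
Let $\beta$, $J$ and the $c_j$ be as in Theorem \ref{thm:ann}(a). Consider the
five principal ideals of $\KK_*(E(x))$ generated by $\{x\}$ and the $\{xc_j\}$.
They all contain $\{x\}\beta$. An element of their intersection is annihilated by
$\{x\}$ and $\{xc_j\}$, hence by $\{c_j\}$. Thus the tame symbol at $x$ sends
symbols in the intersection to symbols in $J$. Since it sends $\{x\}\beta$ to
$\pm\beta$, the class $\{x\}\beta$ is not a sum of such symbols.
\end{proof}

\section{The leading form}

We return to the notation of Section \ref{sec:classes}. The goal of this section
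is Proposition \ref{prop:leading}, which describes the leading form of a class in
terms of its products with the $\{c_b\}$.

Choose multiplicatively independent real numbers $R_1>\dots>R_r>1$. Give
$\kappa=\FF(t_1,\dots,t_r)$ the absolute value for which a polynomial
$\sum f_at^a$ has size $\max\{R^a:f_a\ne0\}$. Its residue field is $\FF$. Every
$f\in\kappa$ has a unique expansion
\begin{equation}\label{eq:pbasis}
f=\sum\nolimits_{0\le a_i<\ell}t^af_a^\ell,
\end{equation}
and the nonzero terms have distinct absolute values.

Set $\eps_i=\dlog t_i$ and $\eps_a=\sum a_i\eps_i$, so that
$d(t^af_a^\ell)=t^af_a^\ell\eps_a$. We expand differential forms in the basis of
wedge products of the $\eps_i$. Let $|\omega|$ be the largest absolute value of a
coefficient of $\omega$. We call $\omega$ \emph{constant} if its coefficients lie
in $\FF$. If $|\omega|\le1$, reducing the coefficients gives a constant form
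$\bar\omega$. We identify $r$-forms with their coefficient of
$\eps_1\wedge\dots\wedge\eps_r$.

We use two additive operators on forms, both defined on coefficients. The
operator $\Phi$ sends $f$ to $f^\ell$. The operator $\Car$ sends $f$ to the term
$f_0$ of \eqref{eq:pbasis}; it extends the Cartier operator. They satisfy
\begin{gather*}
\Car\Phi=1,\qquad \Car d=0,\qquad d\Phi=0,\qquad
\Car(g^\ell\omega)=g\,\Car\omega,\\
|d\omega|\le|\omega|,\qquad |\Car\omega|\le|\omega|^{1/\ell}.
\end{gather*}
If $|\omega|\le1$, then $|d\omega|<1$, and $\overline{\Car\omega}$ is obtained
from $\bar\omega$ by taking $\ell$-th roots of the coefficients. The inverse
Cartier operator is additive modulo exact forms, and is induced by $\Phi$. Hence
an $(r-1)$-form vanishes in $H^r_\ell(\kappa)$ if and only if it can be written
as $\Phi\theta-\theta+d\theta'$.

Set $h=r-1$. For $b\in B$ and $m=m(b)$, write
$P_m=\sum_{i=0}^hp_iX^{\ell^i}$, and put
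\[
g_n(X)=\sum\nolimits_{i=n}^hp_i^{1/\ell^n}X^{\ell^{i-n}-1}
\qquad(0\le n\le h).
\]
These depend only on $m$. Since $p_h\ne0$, we have
$|g_n(b)|=|b|^{\ell^{h-n}-1}$.

\begin{lem}\label{lem:one}
Let $\omega$ be an $h$-form with $P_m(b)\omega=0$ in $H^r_\ell(\kappa)$, and set
$M=\max(1,|\omega|^{1/\ell})$. Then
\[
\Big|\sum_{n=0}^hg_n(b)\,d\Car^n\omega
+\eps_m\wedge\sum_{n=0}^h\Car^n(p_n\omega)\Big|<M.
\]
\end{lem}

\begin{proof}
Write $\eta=P_m(b)\omega=\Phi\theta-\theta+d\theta'$. Then $d\eta=-d\theta$ and
$\Car\eta=\theta-\Car\theta$. For every $T$ it follows that
\[
\sum\nolimits_{n=0}^Td\,\Car^n\eta=-d\,\Car^T\theta .
\]
Choose $T\ge h$ so large that the right side has absolute value less than $|b|$.

If $i<n$, then $|\Car^n(p_ib^{\ell^i}\omega)|\le|b|^{1/\ell}M<|b|M$. The terms
with $i\ge n$ contribute $b\,g_n(b)\,\Car^n\omega$ to $\Car^n\eta$ when $n\le h$,
and there are no such terms when $n>h$. Hence
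\[
\Big|\sum\nolimits_{n=0}^hd\big(b\,g_n(b)\,\Car^n\omega\big)\Big|<|b|M.
\]
Now use $d(b\,g_n(b))=p_n^{1/\ell^n}b\,\eps_m$, and divide by $b$.
\end{proof}

\begin{lem}\label{lem:all}
Let $\omega$ be an $h$-form, and let $\omega_m$ be a constant $h$-form for each
nonzero $m\in\{0,1\}^r$. Suppose that
$P_{m(b)}(b)(\omega-\omega_{m(b)})=0$ in $H^r_\ell(\kappa)$ for every $b\in B$.
Then $|\omega|\le1$, and $\eps_m\wedge(\bar\omega-\omega_m)$ lies in $V_m$ for
every $m$.
\end{lem}

\begin{proof}
Set $M=\max(1,|\omega|^{1/\ell})$ and $A_n=d\Car^n\omega$. Neither changes if a
constant form is subtracted from $\omega$. Lemma \ref{lem:one} therefore gives,
for each $b\in B$ with $m=m(b)$,
\begin{equation}\label{eq:Eb}
\Big|\sum_{n=0}^hg_n(b)A_n
+\eps_m\wedge\sum_{n=0}^h\Car^n\big(p_n(\omega-\omega_m)\big)\Big|<M.
\end{equation}

We first claim that
\begin{equation}\label{eq:An}
|b'|^{\ell^{h-n}-1}|A_n|<M\qquad\text{for }n<h.
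\end{equation}
The monomials $t_1$, $b'$ and $b''$ have the same vector $m$. Subtracting the
expression in \eqref{eq:Eb} for $t_1$ from the one for $b'$, we get
$|\sum_{n<h}G_n'A_n|<M$. Here $G'_n=g_n(b')-g_n(t_1)$ has absolute value
$|b'|^{\ell^{h-n}-1}$. If $h=1$, this is the claim. If $h=2$, then $\ell=2$, and
using $b''$ in the same way we obtain
\[
|QA_0+A_1|<M/|b'|,\qquad |Q'A_0+A_1|<M/|b''|,
\]
where $|Q|=|b'|^2$ and $|Q'|=|b''|^2$. Since $|b''|>|b'|$, subtraction gives
$|b''|^2|A_0|<M/|b'|$. Hence $|b'|^3|A_0|<M$, and then $|b'||A_1|<M$. This proves
\eqref{eq:An}.

Now take $b=t^m$. Then $|b|<|b'|$, so by \eqref{eq:An} we may drop the terms
$g_n(b)A_n$ with $n<h$ from \eqref{eq:Eb}. As $g_h$ is a constant, we get
\begin{equation}\label{eq:Em}
\Big|g_hA_h+\eps_m\wedge\sum\nolimits_{n=0}^h
\Car^n\big(p_n(\omega-\omega_m)\big)\Big|<M.
\end{equation}
Every term here, except possibly $p_0\,\eps_m\wedge\omega$, has absolute value at
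most $M$. Since $p_0\ne0$, it follows that $|\eps_i\wedge\omega|\le M$ for all
$i$. But the forms $\eps_i\wedge\omega$ are, up to sign, the coefficients of
$\omega$. Thus $|\omega|\le M$, which forces $|\omega|\le1$.

We now have $M=1$ and $|A_h|<1$. Reducing \eqref{eq:Em}, we see that the element
$z=\eps_m\wedge(\bar\omega-\omega_m)$ of $\FF$ satisfies
\[
\sum\nolimits_{n=0}^h(p_nz)^{1/\ell^n}=0 .
\]
This equation has at most $\ell^h$ solutions. The additive map
$\sum f_iX^i\mapsto\sum_nf_{\ell^n}^{1/\ell^n}$ vanishes on $\wp(\FF[X])$, so by
Lemma \ref{lem:P} all $\ell^h$ elements of $V_m$ are solutions. Hence $z\in V_m$.
\end{proof}

\begin{prop}\label{prop:leading}
For each nonzero $m\in\{0,1\}^r$, let $\gamma_m\in U^1\subset\KK_r(L)$ have
constant leading form $\omega_m$. Suppose that $\gamma\in\KK_r(L)$ satisfies
$\{c_b\}(\gamma-\gamma_{m(b)})=0$ for all $b\in B$. Then $\gamma$ lies in $U^1$,
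its leading form $\omega$ satisfies $|\omega|\le1$, and
\[
\eps_m\wedge(\bar\omega-\omega_m)\in V_m\qquad\text{for all }m.
\]
\end{prop}

\begin{proof}
Let $(\gamma',\gamma'')$ be the class of $\gamma$ modulo $U^1$. By Lemma
\ref{lem:products}(a), $\{c_b\}\gamma=\{c_b\}\gamma_{m(b)}$ lies in $U^e$. Lemmas
\ref{lem:products}(b) and \ref{lem:P} now give
\[
\dlog\gamma'=\pm\frac{p_0\,b}{P_m(b)}\ \eps_m\wedge\dlog\gamma''
\qquad(b\in B,\ m=m(b)).
\]
The scalars for $b=t_1$ and $b=b'$ have different absolute values, so
$\dlog\gamma'=0$. Hence $\eps_i\wedge\dlog\gamma''=0$ for all $i$. As
$\dlog\gamma''$ is an $(r-1)$-form, it is zero. By Theorem \ref{thm:kato}(i),
$\gamma\in U^1$.

By Lemma \ref{lem:products}(a), applied to $\gamma-\gamma_{m(b)}$, the hypotheses
of Lemma \ref{lem:all} are satisfied. The result follows.
\end{proof}

\section{The two obstructions}

It remains to prove Theorem \ref{thm:ann}. We take the $c_j$ to be the $c_b$ of
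Definition \ref{def:c}. By Lemma \ref{lem:killed}, they annihilate $\beta$.

\begin{proof}[Proof of Theorem \ref{thm:ann}(a)]
Take $r=2$. The assertion about $\ell=2$ is contained in Lemma \ref{lem:witt}.
Suppose that $\beta$ is a sum of symbols, each annihilated by all the $\{c_b\}$.
Applying \eqref{eq:spec}, we see that the same is true in $\KK_2(L)$. There
$\beta$ lies in $U^1$ and has leading form
\[
\eta=\bar\lambda_1\eps_1+\bar\lambda_2\eps_2\ne0 .
\]

Let $\gamma$ be one of these symbols. By Proposition \ref{prop:leading} with all
$\gamma_m=0$, it lies in $U^1$ and its leading form $\omega$ has $|\omega|\le1$.
It suffices to show that $\bar\omega=0$, since the forms $\bar\omega$ add up to
$\eta$.

Write $\bar\omega=z_1\eps_1+z_2\eps_2$. The conditions of Proposition
\ref{prop:leading} for $m=(1,0)$, $(0,1)$ and $(1,1)$ read
\[
z_2\in\FF_\ell\bar\lambda_2,\qquad z_1\in\FF_\ell\bar\lambda_1,\qquad
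z_2-z_1\in\FF_\ell(\bar\lambda_2-\bar\lambda_1).
\]
Since $\bar\lambda_1$ and $\bar\lambda_2$ are independent over $\FF_\ell$, we
conclude that $\bar\omega=n\eta$ for some $n\in\FF_\ell$.

If $\omega\ne0$, Lemma \ref{lem:symbol} provides $u\notin\kappa^\ell$ with
$\omega\wedge du=0$. By \eqref{eq:pbasis},
$du=\sum_{a\ne0}t^au_a^\ell\,\eps_a$, and one coefficient $t^au_a^\ell$ is
strictly larger than the others. Dividing by it and reducing, we get
$n\,\eta\wedge\eps_a=0$ for some nonzero $a\in\FF_\ell^2$. But
$\eta\wedge\eps_a=a_2\bar\lambda_1-a_1\bar\lambda_2$ is nonzero, where
$a=(a_1,a_2)$. Hence $n=0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ann}(b)]
Take $r=3$ and $\ell=2$. Suppose that $\psi\in I^2(E)$ has class $\beta$ and that
$\pf{c_b}\psi=0$ for all $b\in B$. Then $\psi-\varphi$ lies in $I^3(E)$; let
$\xi\in\KK_3(E)$ be its class. By Lemma \ref{lem:witt},
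\[
\{c_b\}(\xi-\xi_{m(b)})=0\qquad\text{for all }b\in B .
\]
Applying \eqref{eq:spec}, we obtain the same relations in $\KK_4(L)$. In
$\KK_3(L)$ the class $\xi_m$ lies in $U^1$. Its leading form is the constant form
\[
\omega_m=\bar\lambda_{i_0}\sum\nolimits_{i<j}m_im_j\,\eps_i\wedge\eps_j,
\qquad\text{and}\qquad
\eps_m\wedge\omega_m=m_1m_2m_3\,\bar\lambda_{i_0}.
\]
By Proposition \ref{prop:leading}, $\xi$ lies in $U^1$ and its leading form
$\omega$ has $|\omega|\le1$. Moreover the $\FF_2$-linear function
$z(m)=\eps_m\wedge\bar\omega$ on $\FF_2^3$ satisfies
\[
z(m)\in m_1m_2m_3\,\bar\lambda_{i_0}+V_m\qquad\text{for all }m\neq0.
\]

In particular, $z$ takes values in the $\FF_2$-span $V$ of the $\bar\lambda_i$.
Pair $V$ with $\FF_2^3$ by the rule $(\bar\lambda_i,m)=m_i$. The generators
$\bar\lambda_i-m_i\bar\lambda_{i_0}$ of $V_m$ pair to zero with $m$, while
$(\bar\lambda_{i_0},m)=1$. Therefore
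\[
(z(m),m)=m_1m_2m_3\qquad\text{for all }m\in\FF_2^3 .
\]
The left side is a quadratic form in $m$, so its sum over $\FF_2^3$ is $0$. The
sum of the right side is $1$. This contradiction finishes the proof.
\end{proof}

\end{document}
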